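\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\N}{\mathscr N}
\newcommand{\W}{\mathcal W}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\numberwithin{equation}{section}

\begin{document}
\title{Central Limit Theorem for the Counting Function and Rough Linear Statistics of Eigenvalues of Band Random Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
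We show that the number of eigenvalues of a band random matrix below a bulk energy $E$ is asymptotically Gaussian, with variance $V(E)\,n/b_n+\pi^{-2}\log n$, for every bandwidth $b_n\to\infty$ and for entries with four moments. We also obtain the Central Limit Theorem for test functions that are only of bounded variation in the bulk, in the optimal range $1\ll b_n\ll n/\log n$.
\end{abstract}

\section{Introduction}

This paper studies the fluctuations of linear eigenvalue statistics of band random matrices when the test function is allowed to have jumps.

We use the model of Li and Soshnikov \cite{LS}. Let $b_n<n/2$ be integers with $b_n\to\infty$, and let $d_n(j,k)=\min\{|j-k|,n-|j-k|\}$ be the distance on the discrete circle $\{1,\dots,n\}$. The real symmetric $n\times n$ matrix $M$ has entries
\begin{equation}\label{model}
M_{jk}=M_{kj}=b_n^{-1/2}W_{jk}\quad\text{if } j\le k,\ d_n(j,k)\le b_n,
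\end{equation}
and all its other entries vanish. The $W_{jk}$ are independent, their laws may depend on $n,j,k$, and
\begin{equation}\label{moments}
\E W_{jk}=0,\qquad \E W_{jk}^2=(1+\delta_{jk})\sigma^2 .
\end{equation}
For $n=2b_n+1$ this is a Wigner matrix. The empirical distribution of the eigenvalues $\lambda_1,\dots,\lambda_n$ converges to the semicircle law $\mu_{sc}$ on $[-2\sqrt2\sigma,2\sqrt2\sigma]$, see \cite{MPK}. The interior of this interval is called the bulk. We write $a_n\ll a_n'$ if $a_n/a_n'\to0$.

Band matrices model disordered wires, and their local spectral properties change near $b_n=\sqrt n$. For the delocalized side of this transition see \cite{YY}, \cite{ER}, and for the localized side see \cite{Dr}, \cite{FZ}. Our results hold on both sides.

The linear statistic of a test function $\varphi:\R\to\R$ and the counting function are
\[
\N_n[\varphi]=\sum_{l=1}^n\varphi(\lambda_l),\qquad \N_n(E)=\#\{l:\lambda_l\le E\}.
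\]
It was proved in \cite{LS} that $(b_n/n)^{1/2}\N_n[\varphi]$ has Gaussian fluctuations if $\sqrt n\ll b_n\ll n$, the entries satisfy a Poincar\'e inequality, and $\varphi'$ is bounded and continuous; see also \cite{AZ}, \cite{JSS}, \cite{AJS}. Shcherbina \cite{Sh2} reached all $1\ll b_n\ll n$, for entries with $4+\varepsilon$ moments and $\varphi$ in the Sobolev space $H^s$, $s>2$. Smooth mesoscopic statistics were treated by Erd\H os and Knowles \cite{EK}. For Gaussian block band matrices with $n=O(b_n^2)$, Ghosal and Remy \cite[Theorem 6.1]{GR} recently bounded the fluctuations of $\N_n(E)$ by $O(\sqrt{b_n})$. We know of no earlier limit theorem for $\N_n(E)$ when $1\ll b_n\ll n$.

More is known for Wigner matrices. Test functions of low regularity are studied in \cite{SW}, \cite{LaS2}. The counting function is asymptotically Gaussian on the scale $\sqrt{\log n}$. This was shown in \cite{Gu}, \cite{OR} for Gaussian ensembles, and in \cite{LaS1}, \cite{BM} for general entries with light tails.

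Here we find the fluctuations of $\N_n(E)$ in the bulk for all growing bandwidths, up to and including the Wigner case, under a fourth moment condition. The same argument handles arbitrary functions of bounded variation in the bulk.

\section{Statement of Main Results}

Let $\gamma_l$ be the density at zero of a sum of $l+1$ independent random variables uniform on $[-1/2,1/2]$. Thus $\gamma_0=\gamma_1=1$ and $\gamma_l=O(l^{-1/2})$. With $\kappa_4$ denoting the fourth cumulant of the off-diagonal $W_{jk}$, set
\begin{equation}\label{V}
V[\varphi]=\frac14\sum_{l\ge1}l\gamma_{l-1}a_l^2+\frac{\kappa_4}{4\sigma^4}a_2^2,\qquad
a_l=\frac2\pi\int_0^\pi\varphi(2\sqrt2\sigma\cos\theta)\cos l\theta\,d\theta .
\end{equation}
This is the variance of \cite{LS}, written in the Chebyshev basis. For the indicator of $(-\infty,E]$ with $E=2\sqrt2\sigma\cos\theta$, $0<\theta<\pi$, it takes the finite positive value
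\[
V(E)=\frac1{\pi^2}\sum_{l\ge1}\frac{\gamma_{l-1}}{l}\sin^2l\theta+\frac{\kappa_4}{4\pi^2\sigma^4}\sin^22\theta .
\]

\begin{thm}\label{thm1}
Let $M$ be the band matrix (\ref{model})--(\ref{moments}), with $b_n\to\infty$ and $b_n<n/2$. Suppose that:
\begin{enumerate}
\item for $j\ne k$, the cumulant $\kappa_4=\E W_{jk}^4-3\sigma^4$ is the same for all $n,j,k$;
\item the variables $W_{jk}^4$, $j\neq k$, and $W_{jj}^2$ are uniformly integrable over $n,j,k$.
\end{enumerate}
Let $E$ lie in the bulk, and put
\[
\Sigma_n^2=V(E)\,\frac n{b_n}+\frac{\log n}{\pi^2}.
\]
Then
\[
\E\N_n(E)=n\mu_{sc}((-\infty,E])+O(n/b_n),\qquad \Var\N_n(E)=(1+o(1))\Sigma_n^2,
\]
and $(\N_n(E)-\E\N_n(E))/\Sigma_n$ converges in distribution to the standard Gaussian law.
\end{thm}

If the diagonal and the off-diagonal entries have two fixed laws, the assumptions say only that $\E W_{12}^4<\infty$. The second theorem concerns general test functions.

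\begin{thm}\label{thm2}
Let $M$ be as in Theorem \ref{thm1}, with $b_n\ll n$. Let $\varphi=\varphi_1+\varphi_2$, where:
\begin{enumerate}
\item $\varphi_1$ has bounded variation and is locally constant outside a compact subset of the bulk;
\item either $b_n\log n\ll n$, or $\varphi_1$ is continuous and $\iint\log_+\frac1{|x-y|}\,|d\varphi_1|(x)\,|d\varphi_1|(y)<\infty$;
\item either $\varphi_2\in H^s(\R)$ for some $s>3/2$, or $\varphi_2'$ is bounded and continuous and the $W_{jk}$ satisfy a Poincar\'e inequality with a common constant.
\end{enumerate}
Then $(b_n/n)^{1/2}(\N_n[\varphi]-\E\N_n[\varphi])$ converges in distribution to the centered Gaussian law with variance $V[\varphi]$, and its variance converges to $V[\varphi]$.
\end{thm}

\begin{rem}
The range $b_n\log n\ll n$ is optimal. By Theorem \ref{thm1}, the conclusion of Theorem \ref{thm2} holds for the indicator of $(-\infty,E]$ only in this range. In particular, finiteness of $V[\varphi]$ does not imply that conclusion for all $b_n\ll n$. The integral condition in assumption 2 holds whenever $\varphi_1$ is absolutely continuous and $\varphi_1'\in L^p$ for some $p>1$.
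\end{rem}

\begin{rem}
The case $\varphi_1=0$ contains \cite[Theorem 2.1]{LS}, and it weakens the smoothness and moment conditions of \cite{Sh2}. That paper also allows general variance profiles and a non-periodic band, which we do not consider. Our method needs the density of $\mu_{sc}$ to be positive. We therefore do not remove the smoothness of $\varphi$ at the spectral edges and beyond them.
\end{rem}

Sections 3 and 4 contain the proofs of Theorems \ref{thm1} and \ref{thm2}. Appendix A states the standard facts that we use. Appendix B contains the proof of one a priori bound.

\section{Proof of Theorem \ref{thm1}}

\subsection{The martingale method}

We reveal the rows of $M$ one at a time, and replace the rows not yet revealed by a deterministic complex potential. Its imaginary part controls the resolvent near the next row, even at real energies. Martingales indexed by the rows are a standard tool, used for band matrices in \cite{Sh2}. Our version is a discrete relative of the method of characteristics \cite{vSW}, and of the practice in physics of growing a wire attached to an absorbing lead \cite{Be}. A smooth boundary phase replaces the eigenvalue count also in \cite{GR}. No local semicircle law is used as an input.

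By scaling we assume $2\sigma^2=1$, so that the bulk is $(-2,2)$. We write $b=b_n$, $\kappa=\kappa_4/\sigma^4\ge-2$, $\xi^\circ=\xi-\E\xi$, and $\Phi(\xi)=\min\{|\xi|^2,|\xi|^3\}$. The symbol $O_{L^p}(a)$ denotes a random variable of $L^p$ norm at most $Ca$.

Fix a compact set $\D_0\subset\{\Im z>0\}\cup(-2,2)$ and let $\D=\D_0\cap\{\Im z>0\}$. \emph{All estimates are uniform in $z\in\D$}, and $n$ is always large. Let $m=m(z)$ be the solution of $m+1/m=-z$ with $\rho:=\Im m>0$. Then $c\le\rho\le|m|\le1$ on $\D_0$. Put $\eta=\Im z$ and
\[
\Psi(z)=\sum_{j=1}^n\arg(\lambda_j-z),\qquad \arg\in[-\pi,0].
\]
With $m'=m(z')$, define the continuous function on $\D_0^2$
\[
\mathcal C(z,z')=\sum_{l\ge1}v_l\Im (m^l)\Im (m'^l),\qquad v_l=\frac{\gamma_{l-1}}l+\frac\kappa4\delta_{l2}\ge0 .
\]
Since $2\cos\theta-z=m^{-1}(1+me^{i\theta})(1+me^{-i\theta})$, the function $\arg(\cdot-z)$ has $a_l=-\frac2l\Im(-m)^l$. Hence, for a finite real measure $\nu$ on $\D_0$,
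\begin{equation}\label{VC}
V\Big[\int\arg(\cdot-z)\,d\nu(z)\Big]=\iint\mathcal C\,d\nu\,d\nu .
\end{equation}

Both theorems rest on the next proposition. In it, $\varepsilon_n$ is a bounded sequence that tends to zero along every subsequence on which $n/b\to\infty$.

\begin{prop}\label{main}
There are martingale differences $Z_1(z),\dots,Z_n(z)$ for the filtration $\F_x=\sigma(M_{ij}:i,j\le x)$, measurable in $z\in\D$, such that
\begin{gather}
\E\Psi(z)=n\big(\arg m^{-1}+\tfrac12\Im m^2\big)+O(n/b),\label{m1}\\
\E\Big(\Psi(z)^\circ-\sum_xZ_x(z)\Big)^2+\sum_x\E\Phi(Z_x(z))\le\varepsilon_nn/b,\label{m2}\\
\sum_x\E\{Z_x(z)Z_x(z')|\F_{x-1}\}=\frac nb\,\mathcal C(z,z')+\Theta(z,z')+O_{L^1}(\varepsilon_nn/b),\label{m3}\\
\E|\Theta(z,z')|\le C\min\big\{\log b,\ 1+\log_+|z-\bar z'|^{-1}\big\}.\label{m4}
\end{gather}
Moreover, if $n\le b^6$, then for almost every $E$ and all $\eta<\eta_0(n,E)$ with $z=E+i\eta\in\D$,
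\begin{equation}\label{m5}
\Theta(z,z)=\log b+O_{L^1}(1).
\end{equation}
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm1}]
For fixed $n$, we have $\Psi(E'+i\eta)\to-\pi\N_n(E)$ boundedly as $\eta\downarrow0$ and then $E'\downarrow E$. So we can choose $z_n$ with $|z_n-E|\le1/n$ such that $\Psi(z_n)=-\pi\N_n(E)+O_{L^2}(1)$, and such that (\ref{m5}) holds if $n\le b^6$. For $E=-2\cos\phi$ we have $m=e^{i\phi}$ and $\pi\mu_{sc}((-\infty,E])=\phi-\frac12\sin2\phi$. Thus (\ref{m1}) gives the mean.

Both $\varepsilon_nn/b$ and $\log(n/b)$ are $o(\Sigma_n^2)$. So is $\log b$ when $n>b^6$. By (\ref{VC}), the sum (\ref{m3}) at $z=z'=z_n$, divided by $\pi^2\Sigma_n^2$, therefore tends to $1$ in $L^1$. The bound (\ref{m2}) controls the remainder and implies the Lindeberg condition. The martingale Central Limit Theorem completes the proof.
\end{proof}

We prove Proposition \ref{main} in Subsections \ref{s:reg}--\ref{s:var}.

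\subsection{Regular times}\label{s:reg}

Indices, which we call sites, are taken modulo $n$. Let $N_y=\{i:0<d_n(i,y)\le b\}$ and $S_{yi}=(2b)^{-1}1_{\{i\in N_y\}}$. The matrix $S$ is symmetric and stochastic. For a set $J$ let $P_J$ be $(2b)^{-1}$ times the coordinate projection on $J$, and let $P_y=P_{N_y}$. For a set $A$ of sites define
\[
r_i=\sum_{j\in A}S_{ij},\qquad s_i=1-r_i,\qquad X_A=M_{AA}-z-m\operatorname{diag}(s_i)_{i\in A},\qquad G=X_A^{-1}.
\]
Matrices such as $G$ are extended by zero. We have the Ward identity
\begin{equation}\label{ward}
\Im G=G^*(\eta+\rho s)G .
\end{equation}
If $s\ge a>0$ on $J\subset A$, it gives
\begin{equation}\label{ward2}
\|(Gf)_J\|^2\le(\rho a)^{-1}\langle f,\Im G\,f\rangle\quad\text{for all }f,\qquad \|G_{JJ}\|\le(\rho a)^{-1}.
\end{equation}
The same holds for the inverse of any principal submatrix of $X_A$.

Let $\Psi(A)=\Im\Tr\log X_A$ be the sum of the arguments of the eigenvalues of $X_A$. For the whole circle it equals $\Psi(z)$. If $\Im X<0$, adding the last row and column changes $\Im\Tr\log X$ by the argument of the Schur complement, which lies in $(-\pi,0)$. Indeed, this is true modulo $2\pi$, it is true at $X=-i$, and both sides are continuous on the convex set $\{\Im X<0\}$.

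We use two kinds of increasing sequences of sets $A_t$, together with their rotations and reflections. Each has a \emph{front} $B_t$.
\begin{itemize}
\item A \emph{sweep} has $A_t=[1,t]$ and $B_t=(t,t+b]$, for $0\le t\le T$, where $T\le\min\{n-2b,b^6\}$.
\item A \emph{closing} has $A_t=A_0\cup[1,t]$ and $B_t=(t,2b]$, for $0\le t\le T=2b$. Here $|A_0|\le b^6$. Either $A_0$ is the complement of $[1,2b]$, or $|A_0|\le n-4b$ and $A_0$ consists of two arcs of length at least $b$ that adjoin $[1,2b]$ on its two sides.
\end{itemize}
In the last case $X_{A_0}$ is the direct sum of the matrices of the two arcs.

At time $t$ we write $x=t+1$ for the next site and $k=k_t=|B_t|$. We write $G=G^t$ for the inverse of $X_{A_t}$, and $\E_t$ for the expectation given $M_{A_tA_t}$. The \emph{window} and its \emph{corner} are
\[
\W_t=A_t\cap\bigcup_{y\in B_t}N_y,\qquad I_t=\{i\in\W_t:s_i<\epsilon k/b\},
\]
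where $\epsilon<1/10$ is a constant. Let $\ell=\lfloor b/2\rfloor$. The \emph{inner arcs} are $J_t^-=(t-\ell,t]$ and, in a closing only, $J^+=(2b,2b+\ell]$. Their sites in $A_t$ have $s_i\ge k/(8b)$. Let $\mathcal J_t$ consist of the inner arcs and the sets $N_y$, $y\in B_t$. Note that $J\cap A_{t'}\subset\W_{t'}$ for all $J\in\mathcal J_t$ and $t'\le t$. Put
\[
\delta_t(J)=\frac1{2b}\sum_{i\in J\cap A_t}(G_{ii}-m),\qquad \delta_t(y)=\delta_t(N_y).
\]

The bound (\ref{ward2}) degenerates on the corner. The following substitute is proved in Appendix B.

\begin{prop}\label{corner}
There are constants $\epsilon,c_0>0$ and $C_0\ge2$ with the following property. For each $t$, outside an event of probability at most $Ce^{-ck}$, if $|\delta_t(J)|\le c_0$ for the inner arcs $J$, then
\begin{equation}\label{R}
\|G_{I_tI_t}\|\le C_0\qquad\text{and, for }t\ge1,\qquad |G_{tt}|\le C_0 .
\end{equation}
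\end{prop}

\begin{defn}
The time $t$ is \emph{regular} if $k\ge k_*$, (\ref{R}) holds, and $|\delta_t(J)|\le k^{-3/4}$ for all $J\in\mathcal J_t$. The first time that is not regular is denoted by $\tau$.
\end{defn}

Here $k_*$ is a large constant. The constants in the bounds that hold at regular times do not depend on it.

By (\ref{R}) and (\ref{ward2}), the block of $G$ indexed by $(\W_t\setminus I_t)\times I_t$ has norm at most $C(b/k)^{1/2}$. Hence (\ref{R}) alone implies, with $\W=\W_t$,
\begin{equation}\label{norm}
\|G_{\W\W}\|\le\frac{Cb}k,\qquad \frac1b\sum_{j\in\W}|G_{ij}|^2\le\frac Ck(1+\Im G_{ii})\quad(i\in\W).
\end{equation}
The window is covered by two of the sets $N_y$. At a regular time we thus have $\sum_{i\in\W}\Im G_{ii}\le Cb$, and so $\|G_{\W\W}\|^2_{HS}\le Cb^2/k$.

Let $t$ be regular. The restriction of $X_{A_{t+1}}$ to $A_t$ is $X_{A_t}+mP_x$. Its inverse $\hat G$ satisfies $\hat G=G-mGP_x\hat G$. Since $\|P_xG_{\W\W}\|\le C/k$ is small, $\hat G$ obeys the same bounds as $G$. Let $\Pi$ be a product of $p$ factors $P_J^{1/2}G'P_{J'}^{1/2}$, where $G'$ is $G$, $\hat G$ or a complex conjugate, and $J,J'$ meet $A_t$ only in $\W_t$. Then
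\begin{equation}\label{prod}
\|\Pi\|\le C^pk^{-p},\qquad\|\Pi\|_{HS}\le C^pk^{1/2-p},\qquad|\Tr\Pi|\le C^pk^{1-p}.
\end{equation}
The trace bound is asserted, and used, for $p\ge2$.

We also need two spectral parameters $z_1,z_2\in\D$. For $a=1,2$ let $(G_a,m_a)$ be $(G(z_a),m(z_a))$ or its complex conjugate, and put $u=m_1m_2$. Regularity and (\ref{R}) then refer to both parameters, and (\ref{prod}) holds for mixed products. Unless two parameters are mentioned, $G_1=G_2=G$ and $u=m^2$. For $y,y'\notin A_t$ define the symmetric kernels
\[
K^t_{yy'}=S_{yy'}+\Tr P_yG_1P_{y'}G_2,\qquad L^t_{yy'}=S_{yy'}+\frac12\sum_{a=1}^2\Tr P_yG_aP_{y'}\bar G_a .
\]
At a regular time both are $O(1/k)$ on $B_t^2$. Since $\sum_{y'\notin A_t}S_{y'j}=s_j$, the Ward identity gives
\begin{equation}\label{rows}
|K_{yy'}-S_{yy'}|\le L_{yy'}-S_{yy'},\qquad\sum_{y'\notin A_t}(L_{yy'}-S_{yy'})\le r_y+C|\delta_t(y)|.
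\end{equation}
In particular, the row sums of $L$ are at most $1+C|\delta_t(y)|$.

\subsection{Estimate of one step}

Let $t<T$ be regular, and let $h=(M_{ix})_{i\in A_t}$. We write $h=P_x^{1/2}\chi$, where $\chi$ has independent standardized coordinates. Put
\[
Q=h^T\hat Gh-\Tr P_x\hat G-M_{xx},\qquad\hat\delta=\Tr P_x\hat G-mr_x,\qquad\omega=\hat\delta+Q .
\]
By (\ref{prod}) and (\ref{qf}), $\E_t|Q|^2\le C/k$ and $\hat\delta=\delta_t(x)+O(1/k)$. The Schur complement formula reads
\begin{equation}\label{schur}
G^{t+1}=\hat G+g\,ww^T,\qquad w=\hat Gh-e_x,\qquad 1/g=1/m-\omega .
\end{equation}
Let $\tilde g=g$ if $|g|\le C_0$, and $\tilde g=m$ otherwise. We have $g-m=gm\omega$, and $|\omega|\ge1/2$ when $|g|>C_0$. So $|\tilde g-m|\le C|\omega|$ and $\tilde g-m=m^2\omega+O(|\omega|^2)$ in both cases. Therefore
\begin{equation}\label{g}
\E_t|\tilde g-m|^2\le C/k,\qquad\E_t(\tilde g-m)=m^2\delta_t(x)+O(1/k).
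\end{equation}

Set $K^t_{x,J}=(2b)^{-1}1_{\{x\in J\}}+\Tr P_xGP_JG$, so that $K^t_{x,N_y}=K^t_{xy}$. Define the errors $\xi_t$ and $\zeta_t$, the latter for two parameters, by
\begin{align}
\delta_{t+1}(J)&=\delta_t(J)+m^2K^t_{x,J}\,\delta_t(x)+\xi_t(J),\label{flow1}\\
K^{t+1}_{yy'}&=K^t_{yy'}+\frac{uK^t_{yx}K^t_{xy'}}{1-uK^t_{xx}}+\zeta_t(y,y').\label{flow2}
\end{align}

\begin{lem}\label{noise}
For each $t$ there is an event $\mathcal G_t$ with $\Prob(\mathcal G_t^c)\le C\exp(-ck_t^{1/5})$ on which the following holds. If $1\le t'\le\min\{t,\tau\}$, then (\ref{R}) holds at time $t'$, and
\begin{equation}\label{sums}
\Big|\sum_{j<t'}\xi_j(J)\Big|\le k_{t'}^{-4/5}\quad(J\in\mathcal J_{t'}),\qquad
\sum_{j<t'}|\zeta_j(y,y')|\le k_{t'}^{-5/4}\quad(y,y'\in B_{t'}).
\end{equation}
\end{lem}

\begin{proof}
Consider one step from a regular time $t$, and let $\Omega$ be the event that (\ref{R}) holds at time $t+1$. On an inner arc of time $t+1$, both $G^{t+1}$ and $\hat G$ have norm at most $Cb/k$ by (\ref{ward2}), and their difference has rank one. Passing from $\hat G$ to $G$, or shifting the arc by one site, also changes $\delta$ by $O(1/k)$. So $|\delta_{t+1}|\le k^{-3/4}+C/k\le c_0$ on the inner arcs. By Proposition \ref{corner}, the probability that $t$ is regular and $\Omega$ fails is at most $Ce^{-ck}$.

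Let $J$ belong to some $\mathcal J_{t'}$ with $t'>t$, and let $y,y'\in B_{t+1}$. On $\Omega$, the rank one matrix $G^{t+1}-\hat G$ has norm at most $Cb/k$ on $\W_{t+1}$. Together with (\ref{prod}), this gives
\begin{equation}\label{bdd}
|\xi_t(J)|\le C/k,\qquad|\zeta_t(y,y')|\le C/k^2\qquad\text{on }\Omega.
\end{equation}

Let $q=w^TP_Jw$. By (\ref{prod}) and (\ref{qf}), $\E_tq=K_{x,J}+O(k^{-2})=O(1/k)$, and the conditional variance of $q$ is $O(k^{-3})$. By (\ref{schur}),
\[
\xi_t(J)=g(q-\E_tq)+(g-m-m^2\delta_t(x))\,\E_tq+O(k^{-2}).
\]
Replace $g$ by $\tilde g$ on the right. By (\ref{g}), the result has conditional mean $O(k^{-2})$ and conditional second moment $O(k^{-3})$. Both bounds persist if we set it to zero whenever it exceeds the level $C/k$ of (\ref{bdd}). The variable so obtained equals $\xi_t(J)$ on $\Omega$.

By (\ref{schur}) again, replacing $\hat G_a$ by $G_a^{t+1}$ in $\Tr P_y\hat G_1P_{y'}\hat G_2$ adds
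\[
g_1w_1^TP_{y'}\hat G_2P_yw_1+g_2w_2^TP_y\hat G_1P_{y'}w_2+g_1g_2(w_1^TP_yw_2)(w_1^TP_{y'}w_2).
\]
The first two terms are $g_a\chi^T\Pi_a\chi$, with $\Pi_a$ as in (\ref{prod}) and $p=3$. Replacing $G_a$ by $\hat G_a$ adds $-m_1\Tr\Pi_1-m_2\Tr\Pi_2+O(k^{-3})$. Also, $w_1^TP_yw_2$ has conditional mean $K_{xy}+O(k^{-2})$ and conditional variance $O(k^{-3})$. From (\ref{g}) and (\ref{qf}) we get $\E_t\{|\zeta_t(y,y')|1_\Omega\}\le Ck^{-5/2}$.

Now sum over the regular steps before time $t'$, and put $k=k_{t'}$. In a sweep at most $b=k$ terms are nonzero. In a closing the fronts have sizes $k+1,\dots,2b$. In both cases the modified $\xi_j$ are $O(1/k)$, their means add up to $O(1/k)$, and their variances add up to $O(k^{-2})$. For $|\zeta_j|1_\Omega$ these three quantities are $O(k^{-2})$, $O(k^{-3/2})$ and $O(k^{-7/2})$. Apply Freedman's inequality (\ref{freedman}), and take a union bound over $J,y,y'$ and $t'\le t$.
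\end{proof}

Equation (\ref{flow2}) without its error term is one step of Gaussian elimination for $1-uK$. Adding a matrix supported on the surviving sites commutes with elimination. So let $t_0\le t<\tau$ and $U=(t_0,t]$, and extend $\zeta_j$ by zero outside $B_{j+1}^2$. On the sites $U\cup B_t$ put
\[
\mathcal E=\sum_{t_0\le j<t}\zeta_j,\qquad \tilde K=K^{t_0}+\mathcal E .
\]
Then
\begin{equation}\label{elim}
K^t_{yy'}=\tilde K_{yy'}+u\tilde K_{yU}(1-u\tilde K_{UU})^{-1}\tilde K_{Uy'}\qquad(y,y'\in B_t).
\end{equation}
For a sweep we have used that (\ref{flow2}) holds with no error when $y$ or $y'$ lies ahead of the new front.

\subsection{Estimate of $\tau$}

\begin{prop}\label{sweep}
In a sweep, on $\mathcal G_T$, all times are regular and $|\delta_t(y)|\le Cb^{-4/5}$ for all $t$ and $y\in B_t$.
\end{prop}

\begin{proof}
We first show that at a regular time
\begin{equation}\label{contr}
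\sum_{y=x+1}^{x+b}|K_{xy}|\le1-c .
\end{equation}
If $t<\ell$, then $r_x\le1/4$, and (\ref{rows}) bounds the sum by $3/4+o(1)$. Let $t\ge\ell$ and $x<y\le x+\ell$. Then $J_t^-\subset A_t\cap N_x\cap N_y$, and $\sum_{i\in J_t^-}\Im G_{ii}\ge cb$. Hence
\[
L_{xy}^2-|K_{xy}|^2\ge2S_{xy}(L_{xy}-\Re K_{xy})=4S_{xy}\sum_{i,j}S_{xi}S_{yj}(\Im G_{ij})^2\ge cb^{-2}.
\]
As $L_{xy}\le C/b$, we get $|K_{xy}|\le L_{xy}-c/b$ for these $\ell$ sites. Now (\ref{rows}) gives (\ref{contr}).

Suppose that all times before $t$ are regular, and put $\Delta_j=|\delta_{j-1}(j)|$ for $j\ge1$. By (\ref{flow1}) and (\ref{sums}), for $t'\le t$ and $y\in B_{t'}$,
\begin{equation}\label{renew}
|\delta_{t'}(y)|\le b^{-4/5}+\sum_{\max\{1,y-b\}\le j\le t'}|K^{j-1}_{jy}|\,\Delta_j .
\end{equation}
Take $t'=y-1$, multiply by $e^{-\lambda(t-y)/b}$, and sum over $y\le t$. By (\ref{contr}), the sum $D=\sum_{y\le t}e^{-\lambda(t-y)/b}\Delta_y$ satisfies $D\le C_\lambda b^{1/5}+e^\lambda(1-c)D$. For a small constant $\lambda>0$ this yields $D\le Cb^{1/5}$. Since $|K|\le C/b$, (\ref{renew}) now gives $|\delta_t(y)|\le Cb^{-4/5}$. The set $J_t^-\cap A_t$ is one of the sets $N_y\cap A_t$. Hence $t$ is regular.
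\end{proof}

\begin{prop}\label{closing}
In a closing, $\Prob(\tau\le t)\le C\exp(-ck_t^{1/5})$. Moreover, for two parameters with $\alpha=1-\Re u>0$, on $\mathcal G_t\cap\{\tau>t\}$,
\begin{equation}\label{Kb}
|K^t_{yy'}|\le C\alpha^{-1}(b^{-1}+k^{-5/4})\qquad(y,y'\in B_t).
\end{equation}
\end{prop}

\begin{proof}
We begin with (\ref{Kb}). For a vector $f$ on $B_0$, (\ref{rows}) at time $0$ gives
\[
\Re\langle f,(1-uK^0)f\rangle\ge\sum_{y,y'\in B_0}S_{yy'}\Big(\frac{2-\alpha}4|f_y-f_{y'}|^2+\frac\alpha4|f_y+f_{y'}|^2\Big)-Cb^{-3/4}\|f\|^2 .
\]
Each half of $B_0$ consists of $b$ mutually adjacent sites, on which $\sum_{y\ne y'}|f_y+f_{y'}|^2\ge2(b-2)\sum_y|f_y|^2$. So the right side is at least $(\alpha/8-Cb^{-3/4})\|f\|^2$.

We use (\ref{elim}) with $t_0=0$. By (\ref{sums}), $|\mathcal E_{yy'}|\le\max\{k,k_{y-1},k_{y'-1}\}^{-5/4}$. Thus $\|\mathcal E\|_{HS}\le Ck^{-1/4}$, and the rows of $\tilde K$ indexed by $B_t$ have squared norm at most $C(b^{-1}+k^{-3/2})$. If $k^{-1/4}\le c\alpha$ with $c$ small, then $\|(1-u\tilde K_{UU})^{-1}\|\le C/\alpha$, and (\ref{Kb}) follows. Otherwise (\ref{Kb}) follows from $|K^t_{yy'}|\le C/k$.

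We turn to $\tau$. Every $J\in\bigcup_t\mathcal J_t$ meets $A_0$ in a terminal segment of one of its arcs, of length at most $b$. Each arc is the final set of a sweep in either direction. So Proposition \ref{sweep} gives $|\delta_0(J)|\le Cb^{-4/5}$ for all these $J$, and then Proposition \ref{corner} shows that time $0$ is regular. Both statements fail with probability at most $C\exp(-cb^{1/5})$.

Suppose that they hold, that $\mathcal G_t$ holds, that $\tau\ge t$, and that $k_t\ge k_*$. For $u=m^2$ we have $\alpha\ge2\rho^2$. By (\ref{flow1}), (\ref{sums}) and (\ref{Kb}), the numbers $D_j=\max_{y\in B_j}|\delta_j(y)|$ satisfy
\[
D_{t'}\le Ck_{t'}^{-4/5}+C\sum_{j<t'}(b^{-1}+k_j^{-5/4})D_j\qquad(t'\le t).
\]
The coefficients have a bounded sum, so Gronwall's inequality gives $D_{t'}\le Ck_{t'}^{-4/5}$. For an inner arc $J$, (\ref{flow1}) and $|K^j_{j+1,J}|\le C/k_j$ then give $|\delta_t(J)|\le Ck_t^{-4/5}$. As $k_*$ is large, $t$ is regular.
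\end{proof}

From now on, estimates in $L^p$ at time $t$ refer to random variables multiplied by $1_{\{\tau>t\}}$.

\begin{lem}\label{diag}
In a sweep or a closing, $G^t_{ii}=m+O_{L^2}(k^{-1/2})$ for every $i\in\W_t$.
\end{lem}

\begin{proof}
At a regular time put $\theta_i=(1+|G_{ii}|)/k$. By (\ref{norm}) and (\ref{qf}), $\E_t|w_i|^4\le C\theta_i^2$ and $\E_tw_i^2=(GP_x\hat G)_{ii}+O(\theta_i/k)$. If the next time is also regular, the increment of $G_{ii}$ is $\tilde gw_i^2-m(GP_x\hat G)_{ii}$. By (\ref{g}), this variable has conditional mean $O(k^{-1/2}\theta_i)$ and conditional second moment $O(\theta_i^2)$.

When the site $i$ is added, $G_{ii}-m$ satisfies the asserted bound by (\ref{g}). For $i\in A_0$ in a closing, the bound at time $0$ follows from the lemma for sweeps, Proposition \ref{sweep} and (\ref{norm}). Let $\beta_t$ be the largest $L^2$ norm of $G^t_{ii}-m$ over $i\in\W_t$. Summing the means and the martingale parts of the increments separately, we get
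\[
\beta_t\le Ck_t^{-1/2}\big(1+\max_{j<t}\beta_j\big).
\]
Since $k_*$ is large, induction gives $\beta_t\le1$, and the lemma follows.
\end{proof}

Put $Y=b^{-2}\sum_{i\in\W_t}|\hat G_{ii}-m|^2$. At a regular time $Y\le C/k$. Since $|\hat G_{ii}-G_{ii}|\le C\theta_i$, Lemma \ref{diag} gives $Y=O_{L^1}(1/(bk))$. Thus both $Y$ and $(Y/b)^{1/2}$ are $O_{L^2}(k^{-3/2})$. Let $Q_a$ be the variable $Q$ formed with $G_a$. By (\ref{qf}),
\begin{equation}\label{QQ}
\E_t\{Q_1Q_2\}=2K^t_{xx}+\frac{2+\kappa ur_x}{2b}+O_{L^2}(k^{-3/2}).
\end{equation}

The off-diagonal part of the form $Q$ has conditional third absolute moment $O(k^{-3/2})$. The remaining part, $(2b)^{-1}\sum_i\hat G_{ii}(\chi_i^2-1)-M_{xx}$, has conditional variance at most $C(b^{-1}+Y)$. In a sweep, $|\hat G_{ii}|\le C$. Truncating the entries at a large constant $R$ then splits this part into a term with third absolute moment at most $C_Rb^{-3/2}$ and a term with variance $o_R(1)/b$. Here $o_R(1)\to0$ as $R\to\infty$, by uniform integrability. Since $\Phi(a+a')\le C(|a|^3+|a'|^2)$, we obtain
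\begin{equation}\label{lind}
\E_t\Phi(Q)=O_{L^2}(b^{-1}+k^{-3/2})\ \text{ in a closing},\qquad\E_t\Phi(Q)=o(b^{-1})\ \text{ in a sweep}.
\end{equation}

\subsection{The limit of $K_{xx}$}

\begin{prop}\label{limit}
Consider a sweep with two parameters, and fix an integer $p\ge3$. If $t\ge pb$, then on $\mathcal G_t\cap\{\tau>t\}$,
\[
\Big|2b\,uK^t_{xx}-\sum_{l\ge2}\frac{\gamma_{l-1}}lu^l\Big|\le Cp^{-1/2}+o(1)\qquad(b\to\infty).
\]
\end{prop}

\begin{proof}
We use (\ref{elim}) with $t_0=t-pb$. Define vectors on $U$ by $f_i=\sum_{y\in B_t}S_{iy}$ and $a_i=S_{ix}$. By (\ref{rows}) there is $\vartheta=1-O(b^{-3/4})$ such that $\Lambda=\vartheta L^{t_0}_{UU}$ satisfies $\vartheta f\le\one-\Lambda\one$ entrywise. Telescoping, we find
\begin{equation}\label{tele}
\vartheta\sum_{l\ge j}\Lambda^lf\le\Lambda^j\one\qquad(j\ge0).
\end{equation}
Also $\Lambda\ge\vartheta S_{UU}$. From any site of $U$, the walk with transition matrix $S$ leaves $U$ into $B_t$ within $2p+1$ steps with probability at least $4^{-2p-1}$. So $\one\le C_p\sum_{l\le2p}\Lambda^lf$, and (\ref{tele}) shows that $\sum_{l\geq0}\Lambda^l$ has norm at most $C_p$ on $\ell^\infty(U)$.

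The matrix $\vartheta K^{t_0}_{UU}$ is dominated entrywise by $\Lambda$. By (\ref{sums}), the entries of $\tilde K-\vartheta K^{t_0}$ are $O(b^{-5/4})$, so its norm on $\ell^\infty(U)$ is $O(pb^{-1/4})$. Therefore
\[
K^t_{xx}=\sum_{l\ge0}u^{l+1}a^T(\vartheta K^{t_0}_{UU})^la+O(C_pb^{-5/4}).
\]

The kernels $K^{t_0}$ and $L^{t_0}$ agree with $S$ outside $B_{t_0}^2$. For $l\le p-1$ we may thus replace them by $S$ in $(K^{t_0}_{UU})^la$ and $\Lambda^la$. Each site in the support of $a$ is adjacent to all other sites of $J_t^-$, where $f\ge1/4$. Hence $a\le Cb^{-1}\Lambda f$. By (\ref{tele}), the terms with $l\ge p-1$ contribute at most
\[
Cb^{-1}a^T\Lambda^{p-1}\one\le Cb^{-1}a^TS_{UU}^{p-1}\one\le Cb^{-1}p^{-1/2}.
\]
The last step is the Sparre Andersen bound for the probability that the walk from $x$ stays to the left of $x$ for $p$ steps.

For $2\le l\le p$, the number $a^TS_{UU}^{l-2}a$ is the probability that the walk returns to $x$ at step $l$ and stays to the left of $x$ in between. The probability of a return at step $l$ is $(\gamma_{l-1}+o(1))/(2b)$, by a Riemann sum. Closed paths whose maximum is attained twice contribute $O(C_lb^{-2})$. For any other closed path, exactly one cyclic shift of its steps starts at the maximum. So $2b\,a^TS_{UU}^{l-2}a\to\gamma_{l-1}/l$. Finally, $\sum_{l>p}\gamma_{l-1}/l\le Cp^{-1/2}$.
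\end{proof}

In a sweep $r_x=1/2$ for $t\ge b$. Combining Propositions \ref{sweep} and \ref{limit} with (\ref{QQ}), we get
\begin{equation}\label{QQlim}
b\,u\,\E_t\{Q_1Q_2\}1_{\{\tau>t\}}-\sum_{l\ge1}v_lu^l\to0\quad\text{in }L^2,\qquad\text{as }b\to\infty\text{ and }t/b\to\infty .
\end{equation}
The left side is bounded for all $t$.

\subsection{Variance}\label{s:var}

We now prove Proposition \ref{main}.

\medskip\noindent\emph{Step 1. The increments of $\Psi$.}
Write $\Psi_t=\Psi(A_t)$. At a regular time,
\[
\Psi_{t+1}-\Psi_t=-\Im\Tr\log(1-mP_x\hat G)+\arg(1/m-\omega).
\]
By (\ref{prod}), the first term is $\Im(m^2r_x+m\hat\delta+\frac12m^2K_{xx})+O(k^{-2})$. Write the second as $\arg m^{-1}-\Im(m\omega)+\psi$. Taylor's formula for small $\omega$, and boundedness of the argument otherwise, give
\[
|\psi+\tfrac12\Im(m\omega)^2|+\psi^2\le C\Phi(\omega)\le C(k^{-3/2}+\Phi(Q)).
\]
Thus $\Psi_{t+1}-\Psi_t=\phi_t+Z_{t+1}+Z'_{t+1}+d_t$, where
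\[
\phi_t=\arg m^{-1}+r_x\Im m^2,\qquad Z_{t+1}=-\Im(mQ),\qquad Z'_{t+1}=\psi-\E_t\psi .
\]
The drift $d_t$ is known at time $t$, and
\begin{equation}\label{drift}
d_t=\tfrac12\Im\big(m^2(K_{xx}-\E_tQ^2)\big)+O(k^{-3/2}+\E_t\Phi(Q)).
\end{equation}
For $t\ge\tau$ we set $Z_{t+1}=Z'_{t+1}=d_t=0$. We claim that
\begin{equation}\label{dec}
\Psi_T-\Psi_0=\sum_{t<T}(\phi_t+Z_{t+1}+Z'_{t+1}+d_t)+O_{L^2}(1).
\end{equation}
The error vanishes if $\tau\ge T$. Otherwise it equals $\Psi_T-\Psi_\tau-\sum_{t\ge\tau}\phi_t=O(b^6)$. By Propositions \ref{sweep} and \ref{closing}, this crude bound suffices for a sweep, and for a closing on $\{\tau=0\}$.

In a closing with $\tau\ge1$, consider the regular time $t=\tau-1$, for which $\Psi_{t+1}-\Psi_t=O(1)$. Deleting the $k$ sites of $B_t$ from $X_{A_T}$ changes $\Psi_T$ by at most $\pi k$ and leaves the matrix $X_{A_t}+mP$, where $P=\sum_{y\in B_t}P_y$. Interpolating linearly between this matrix and $X_{A_t}$, we find
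\[
\Psi_T-\Psi_t=\sum_j\operatorname{Arg}(1+\mu_j)+O(k).
\]
Here $\mu_j$ are the eigenvalues of $mP^{1/2}GP^{1/2}$ and $\operatorname{Arg}$ is the principal value. We have $|\operatorname{Arg}(1+\mu)-\Im\mu|\le C|\mu|^2$. Regularity gives $|\sum\mu_j|\le Ck$ and $\sum|\mu_j|^2\le(k/2b)^2\|G_{\W\W}\|^2_{HS}\le Ck$. So the error is $O(k_\tau+1)$, which is bounded in $L^2$ by Proposition \ref{closing}. This proves (\ref{dec}).

\medskip\noindent\emph{Step 2. Closings.}
By (\ref{Kb}), (\ref{QQ}), (\ref{lind}) and (\ref{drift}), the three numbers $\|d_t\|_{L^2}$, $\E (Z_{t+1}')^2$ and $\E\Phi(Z_{t+1})$ are at most $C(b^{-1}+k^{-5/4})$. Off $\mathcal G_t$ we have used $|K_{xx}|\le C/k$. Summing over $k\le2b$, we get
\begin{equation}\label{cl}
\Psi_T-\Psi_0=\sum_{t<T}(\phi_t+Z_{t+1})+O_{L^2}(1),\qquad\sum_{t<T}\E\Phi(Z_{t+1})\le C.
\end{equation}

Let $\Theta(z,z')=\sum_t\E_t\{Z_{t+1}(z)Z_{t+1}(z')\}$. At times regular for both parameters,
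\begin{equation}\label{ZZ}
Z_{t+1}(z)Z_{t+1}(z')=\tfrac12\Re\big(m\bar m'Q(z)\overline{Q(z')}-mm'Q(z)Q(z')\big).
\end{equation}
Put $\alpha=1-\Re m\bar m'$, which is at most $1-\Re mm'$. Since $1-|m|^2=\eta|m|^2/\rho$,
\[
2\alpha=|m-m'|^2+2-|m|^2-|m'|^2\ge c|z-\bar z'|^2 .
\]
Each term of $\Theta$ is $O(1/k)$. By (\ref{Kb}) and (\ref{QQ}) it is also $O_{L^1}(\alpha^{-1}(b^{-1}+k^{-5/4}))$. The first bound alone gives $|\Theta|\le C\log b$. Using the second one for $\alpha^{-4}\le k\le\alpha b$, we get (\ref{m4}).

Suppose next that $A_0$ is the complement of $B_0$, and let $z=z'$. By (\ref{Kb}), (\ref{QQ}) and (\ref{ZZ}),
\[
\E_tZ_{t+1}^2=|m|^2L_{xx}+O_{L^1}(b^{-1}+k^{-5/4}).
\]
Now $B_t$ is the complement of $A_t$, so the identity (\ref{ward}) gives
\[
\sum_{y\in B_t}L_{xy}=1+O\big(k^{-3/4}+\min\{1,\eta\|G\|^2\}\big).
\]
The function $\det X_{A_t}$ is analytic in $z$ across $(-2,2)$ and is not identically zero. By Fubini's theorem, for almost every $E$ all the matrices $X_{A_t}$ are almost surely invertible at $z=E$. For such $E$ and small enough $\eta\le1/b$, we have $\E\min\{1,\eta\|G^t\|^2\}\le1/b$ for all $t$. For $y\in B_t$, the sets $N_x$ and $N_y$ differ in $O(k)$ sites. So (\ref{norm}) and Lemma \ref{diag} give $L_{xy}=L_{xx}+O_{L^1}(1/b)$. It follows that $L_{xx}=k^{-1}+O_{L^1}(b^{-1}+k^{-7/4})$. Summing over $t$ and using Proposition \ref{closing}, we obtain (\ref{m5}).

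\medskip\noindent\emph{Step 3. Sweeps.}
Here $|d_t|\le C/b$. By (\ref{lind}), (\ref{QQlim}), (\ref{drift}) and Proposition \ref{limit}, $\|d_t^\circ\|_{L^2}=o(1/b)$ as $b,t/b\to\infty$. The triangle inequality is too weak to bound the variance of $\sum d_t$. Instead we show that
\begin{equation}\label{future}
H_t:=\E_t\sum_{t\le j<T}d_j^\circ=O_{L^2}(1).
\end{equation}
By (\ref{dec}) for the sweeps of lengths $T$ and $t$, we have $H_t=(\E_t\Psi_T-\Psi_t)^\circ+O_{L^2}(1)$. For $b\le t\le T-3b$, we can also reach $[1,T]$ by closing the gap between $[1,t]$ and $(t+2b,T]$. Then (\ref{cl}) gives
\[
\Psi_T=\Psi_t+\Psi((t+2b,T])+\text{const}+\mathcal Z+O_{L^2}(1),
\]
where $\mathcal Z$ has mean zero given the entries of both arcs. The second term is independent of the first arc. This proves (\ref{future}) for such $t$. For $t>T-3b$ it follows from $|d_j|\le C/b$, and for $t<b$ from $H_t=\E_tH_b+O(1)$.

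Consequently,
\[
\Var\sum_{t<T}d_t\le2\sum_{t<T}\E\{d_t^\circ H_t\}\le C\sum_{t<T}\|d_t^\circ\|_{L^2}.
\]
Together with (\ref{dec}), (\ref{lind}), (\ref{QQlim}) and (\ref{ZZ}), this yields
\begin{equation}\label{sw}
\begin{gathered}
\E\Psi_T=\sum_{t<T}\phi_t+O(1+T/b),\qquad
\E\Big(\Psi_T^\circ-\sum_{t<T}Z_{t+1}\Big)^2+\sum_{t<T}\E\Phi(Z_{t+1})\le C+\varepsilon T/b,\\
\sum_{t<T}\E_t\{Z_{t+1}(z)Z_{t+1}(z')\}=\frac Tb\,\mathcal C(z,z')+O_{L^1}(\varepsilon T/b).
\end{gathered}
\end{equation}
Here $\varepsilon$ is bounded, and tends to zero as $b,T/b\to\infty$.

\medskip\noindent\emph{Step 4. The whole circle.}
If $n\le b^6$, sweep $[1,n-2b]$ and then close the remaining gap. Each pair of adjacent sites is counted once in $\sum_xr_x$, so this sum equals $n/2$. Step 2 and (\ref{sw}) give all the assertions.

If $n>b^6$, divide $[1,n]$ into consecutive arcs $A^{(j)}$ with lengths between $b^4$ and $2b^4$. Sweep each of them, and set $\Theta=0$. It remains to estimate
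\[
\mathcal R=\Psi(z)-\sum_j\Psi(A^{(j)}).
\]
Delete the first $b$ and the last $b$ sites of $A^{(j)}$, both from $M-z$ and from $X_{A^{(j)}}$. This changes $\mathcal R$ by $O(b)$. The interior of the arc now splits off from $M-z$, and its two contributions cancel. So changing all the entries $M_{i,i+l}$ with $i\in A^{(j)}$ and $0\le l\le b$ changes $\mathcal R$ by $O(b)$. The Efron--Stein inequality gives $\Var\mathcal R\le Cn/b^2$. Deleting these sites in all arcs at once gives $|\mathcal R|\le Cn/b^3$. Finally, $\sum_xr_x=|A^{(j)}|/2+O(b)$ on each arc. The arcs are independent, so summing (\ref{sw}) over them completes the proof of Proposition \ref{main}.\qed

\section{Proof of Theorem \ref{thm2}}

We keep the normalization $2\sigma^2=1$. The first lemma adapts an argument of Shcherbina \cite{Sh1}, \cite{Sh2}.

\begin{lem}\label{sob}
If $s>3/2$, then $\Var\N_n[\varphi]\le C_s\|\varphi\|_{H^s}^2\,n/b$.
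\end{lem}

\begin{proof}
By (\ref{shch}), it suffices to show that $\int\Var\Tr(M-E-i\eta)^{-1}dE\le Cn/(b\eta^3)$. Fix a site $x$. Let $G$ now be the resolvent of $M$ with the site $x$ removed, and let $h$ be the off-diagonal part of column $x$. Put $F(z)=z-M_{xx}+h^TGh$, and let $F_0=z+\Tr P_xG$ be its mean over that column. Then
\[
\Tr(M-z)^{-1}-\Tr G=-F'/F,\qquad|F'/F|\le1/\eta .
\]
Therefore
\[
\Big|\frac{F'}F-\frac{F_0'}{F_0}\Big|\le\frac{|F'-F_0'|+|F-F_0|/\eta}{|F_0|}.
\]
By (\ref{qf}), the numerator has mean square at most $C(1+\Tr P_xGG^*)/(b\eta^2)=C\Im F_0/(b\eta^3)$ over the column. So the variance of the trace over this column is at most $C\Im(-1/F_0)/(b\eta^3)$. The function $-1/F_0$ is the Stieltjes transform of a probability measure, hence $\int\Im(-1/F_0)\,dE=\pi$. Summing these bounds over the martingale differences indexed by $x$ proves the claim.
\end{proof}

\begin{lem}\label{dense}
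The real linear span $\mathcal A$ of the functions $\arg(\cdot-z)-\arg(\cdot-z')$, with $\Im z,\Im z'>0$, is dense in $H^s(\R)$.
\end{lem}

\begin{proof}
These functions and all their derivatives are in $L^2$. Differentiating in $\Re z$, we see that the closure of $\mathcal A$ contains all translates of $(1+\lambda^2)^{-1}$. The Fourier transform of this function has no zeros, so its translates span a dense subspace.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Suppose first that $\varphi_2\in\mathcal A$. There are finite real measures $\nu^\pm$, compactly supported in $(-2,2)$, such that
\[
\varphi_1(\lambda)=\text{const}-\pi\int1_{\{\lambda\le E\}}\,d\nu^+(E)-\pi\int1_{\{\lambda<E\}}\,d\nu^-(E).
\]
If $\varphi_1$ is continuous, we take $\nu^-=0$. Let $\nu_n$ be the sum of the images of $\nu^\pm$ under $E\mapsto E\pm h_n+ih_n^2$ and of the finitely supported measure that represents $\varphi_2$. If $h_n\downarrow0$ fast enough, bounded convergence gives
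\[
\N_n[\varphi]^\circ=\int\Psi(z)^\circ\,d\nu_n(z)+O_{L^2}(1).
\]

By (\ref{m2}) and Minkowski's inequality, we may replace the integral by the sum of the martingale differences $\int Z_x\,d\nu_n$. The function $\Phi$ is comparable to the convex function $|\xi|^3/(1+|\xi|)$. So (\ref{m2}) and Jensen's inequality give the Lindeberg condition on the scale $(n/b)^{1/2}$. Under either alternative in assumption 2, (\ref{m4}) gives
\[
\iint\E|\Theta|\,d|\nu_n|\,d|\nu_n|=o(n/b).
\]
By (\ref{m3}), (\ref{VC}) and the continuity of $\mathcal C$, the sum of the conditional variances, multiplied by $b/n$, tends to $V[\varphi]$ in $L^1$. The theorem follows in this case.

In general we approximate $\varphi_2$ by elements of $\mathcal A$. By (\ref{V}), $V^{1/2}$ is a seminorm, and $V[f]\le C\sup_{[-2,2]}|f'|^2$. If $\varphi_2\in H^s$, Lemmas \ref{sob} and \ref{dense} therefore let us pass to the limit. Under the Poincar\'e inequality we have, as in \cite{LS},
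\[
\frac bn\Var\N_n[f]\le\frac Cn\,\E\Tr f'(M)^2\to C\int (f')^2\,d\mu_{sc}
\]
for every $f$ with bounded continuous derivative. It is then enough to approximate $\varphi_2$ in $C^1[-2,2]$, which Lemma \ref{dense} allows.
\end{proof}

\appendix
\section{Standard Facts}

\emph{Quadratic forms.} Let $\chi_i$ be independent and real, with mean $0$, variance $1$ and fourth cumulant $\kappa$. For complex symmetric matrices $A,A'$ and a vector $a$, expanding the products gives
\begin{equation}\label{qf}
\begin{gathered}
\E\{(\chi^TA\chi)^\circ(\chi^TA'\chi)^\circ\}=2\Tr AA'+\kappa\sum_iA_{ii}A'_{ii},\\
\E\Big|\sum_{i\ne j}A_{ij}\chi_i\chi_j\Big|^4\le C\|A\|_{HS}^4,\qquad\E|a^T\chi|^4\le C\|a\|^4 .
\end{gathered}
\end{equation}
In particular, $\Var\chi^TA\chi\le C\|A\|_{HS}^2$ for every matrix $A$.

\emph{Hanson--Wright inequality} \cite{RV}. If the $\chi_i$ are independent, centered and uniformly subgaussian, then
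\[
\Prob(|(\chi^TA\chi)^\circ|\ge\lambda)\le2\exp\big(-c\min\{\lambda^2/\|A\|_{HS}^2,\lambda/\|A\|\}\big).
\]

\emph{Freedman's inequality} \cite{Fr}. If complex martingale differences satisfy $|\xi_j|\le a$, and their conditional variances add up to at most $v$, then
\begin{equation}\label{freedman}
\Prob\Big(\Big|\sum_j\xi_j\Big|\ge\lambda\Big)\le4\exp\Big(-\frac{c\lambda^2}{v+a\lambda}\Big).
\end{equation}

\emph{Martingale Central Limit Theorem} \cite[Chapter 3]{HH}. Consider an array of real martingale differences $\xi_{nj}$. Suppose that the sum of the conditional variances tends to a constant $v$ in probability, and that $\sum_j\E\{\xi_{nj}^21_{\{|\xi_{nj}|>a\}}\}\to0$ for each $a>0$. Then $\sum_j\xi_{nj}$ converges in distribution to the centered Gaussian law with variance $v$.

\emph{Sparre Andersen bound} \cite[Chapter XII]{Fe}. A random walk from $0$ with symmetric i.i.d.\ steps is strictly negative at times $1,\dots,p$ with probability at most $4^{-p}\binom{2p}p\le p^{-1/2}$.

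\emph{Shcherbina's inequality} \cite{Sh1}, \cite[Proposition 2]{Sh2}. For $s>1/2$,
\begin{equation}\label{shch}
\Var\N_n[\varphi]\le C_s\|\varphi\|_{H^s}^2\int_0^\infty e^{-\eta}\eta^{2s-1}\int_\R\Var\Tr(M-E-i\eta)^{-1}\,dE\,d\eta .
\end{equation}

\section{Proof of Proposition \ref{corner}}

The site $t-b+j$, $1\le j\le b$, has at least $\min\{j,k\}$ neighbors in $B_t$ if it lies in $A_t$. In a closing the same is true of $3b+1-j$. Every site of the window has one of these forms, and a corner site must have $j<2\epsilon k$. So $I=I_t$ has the following property:
\begin{quote}
$|I|\le4\epsilon k$, and for each $i\in I$ there is an inner arc $J(i)\subset A_t$ with $J(i)\setminus I\subset N_i$.
\end{quote}
We may assume $4\epsilon k\ge1$, since for bounded $k$ there is nothing to prove. Then $I=\{t\}$ has the same property, unless $|A_t|<\ell$. In that case $s_t\ge3/4$, and (\ref{ward2}) bounds $G_{tt}$. It therefore suffices to bound $\|G_{II}\|$ for a set $I$ with this property.

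Let $G^{(I)}$ be the inverse of $X_{A_t}$ with the sites of $I$ removed, extended by zero. Put $\Gamma=\Im G^{(I)}\ge0$, and let $\Xi$ be the block of $M$ indexed by $(A_t\setminus I)\times I$. It is independent of $\Gamma$. The Schur complement formula gives
\[
-\Im\big((G_{II})^{-1}\big)\ge\Xi^T\Gamma\,\Xi .
\]
So we need a constant lower bound for the right side.

Let $J=\bigcup_iJ(i)$. By (\ref{ward2}), both $G_{JJ}$ and $G^{(I)}_{JJ}$ have norm at most $8b/(\rho k)$. Their difference has rank at most $|I|$. Hence their traces over any $J(i)$ differ by at most $C\epsilon b$. If $c_0$ and $\epsilon$ are small, the hypothesis on $\delta_t$ therefore implies
\begin{equation}\label{Gam}
\|\Gamma_{JJ}\|\le Db/k,\qquad b/D\le\sum_{j\in J(i)}\Gamma_{jj}\le Db\quad(i\in I),
\end{equation}
with a constant $D$ that does not depend on $\epsilon$. From now on we fix $\Gamma$ satisfying (\ref{Gam}) and use only the randomness of $\Xi$. The large entries will be frozen and projected away, in the spirit of \cite{Ti}.

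Choose a constant $R$ such that $\Prob(|W_{ji}|\le R)\ge1/2$, and such that the variance of $W_{ji}$ given $|W_{ji}|\le R$ is at least $1/4$. Call a pair $(j,i)$ \emph{active} if $j\in J(i)\setminus I$ and $|W_{ji}|\le R$. By Hoeffding's inequality and (\ref{Gam}), outside an event of probability $|I|e^{-ck}$,
\[
\sum_{j:\,(j,i)\text{ active}}\Gamma_{jj}\ge\frac b{4D}\qquad\text{for every }i\in I.
\]
Condition on the set of active pairs and on all the other entries. Then $\Xi=\Xi_0+\Xi_1$, where $\Xi_0$ is deterministic and $\Xi_1$ is supported on the active pairs. The entries of $\Xi_1$ there are independent and centered, are bounded by $2R/\sqrt b$, and have variance at least $1/(4b)$.

Let $\Pi$ be the orthogonal projection on the complement of the range of $\Gamma^{1/2}\Xi_0$, and let $F$ consist of the columns of $\Pi\Gamma^{1/2}$ indexed by $J$. Then
\[
\Xi^T\Gamma\,\Xi\ge\Upsilon:=\Xi_1^TF^TF\,\Xi_1 .
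\]
The rank of $1-\Pi$ is at most $|I|$. So the projection reduces the sum of the squared column norms by at most $|I|Db/k\le4\epsilon Db$. For $\epsilon\le1/(32D^2)$, the diagonal matrix $\E\Upsilon$ is thus at least $1/(32D)$.

For a real unit vector $f$, the coordinates of $\sqrt b\,\Xi_1f$ are independent, centered and uniformly subgaussian. By (\ref{Gam}), the matrix $F^TF/b$ has norm at most $D/k$ and squared Hilbert--Schmidt norm at most $2D^2/k$. The Hanson--Wright inequality gives
\[
\Prob\Big(|f^T(\Upsilon-\E\Upsilon)f|>\frac1{128D}\Big)\le2e^{-c_1k},
\]
where $c_1$ does not depend on $\epsilon$. Take a union bound over a $\frac14$-net of the unit sphere with at most $9^{4\epsilon k}$ points. If $\epsilon$ is small, then $\|\Upsilon-\E\Upsilon\|\le1/(64D)$ with probability at least $1-2e^{-c_1k/2}$. On this event $\Upsilon\ge1/(64D)$, and hence $\|G_{II}\|\le64D$.\qed

\begin{thebibliography}{99}
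\bibitem{AJS} K. Adhikari, I. Jana and K. Saha. Linear eigenvalue statistics of random matrices with a variance profile. arXiv:1901.09404.
\bibitem{AZ} G. W. Anderson and O. Zeitouni. A CLT for a band matrix model. \emph{Probab. Theory Related Fields} 134, 2006.
\bibitem{Be} C. W. J. Beenakker. Random-matrix theory of quantum transport. \emph{Rev. Mod. Phys.} 69, 1997.
\bibitem{BM} P. Bourgade and K. Mody. Gaussian fluctuations of the determinant of Wigner matrices. arXiv:1811.06815.
\bibitem{Dr} R. Drogin. Localization of one-dimensional random band matrices. arXiv:2508.05802.
\bibitem{EK} L. Erd\H os and A. Knowles. The Altshuler--Shklovskii formulas for random band matrices I, II. arXiv:1309.5106, arXiv:1309.5107.
\bibitem{ER} L. Erd\H os and V. Riabov. The zigzag strategy for random band matrices. arXiv:2506.06441.
\bibitem{FZ} J. Fan and G. Zou. Poisson statistics of one-dimensional random band matrices. arXiv:2609.23389.
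\bibitem{Fe} W. Feller. \emph{An Introduction to Probability Theory and Its Applications}, Vol. II. Wiley, 1971.
\bibitem{Fr} D. Freedman. On tail probabilities for martingales. \emph{Ann. Probab.} 3, 1975.
\bibitem{GR} P. Ghosal and G. Remy. Quantum unique ergodicity and the critical crossover for 1-d Gaussian band matrices. arXiv:2611.15085.
\bibitem{Gu} J. Gustavsson. Gaussian fluctuations of eigenvalues in the GUE. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 41, 2005.
\bibitem{HH} P. Hall and C. C. Heyde. \emph{Martingale Limit Theory and Its Application}. Academic Press, 1980.
\bibitem{JSS} I. Jana, K. Saha and A. Soshnikov. Fluctuations of linear eigenvalue statistics of random band matrices. arXiv:1412.2445.
\bibitem{LaS1} B. Landon and P. Sosoe. Applications of mesoscopic CLTs in random matrix theory. \emph{Ann. Appl. Probab.} 30, 2020.
\bibitem{LaS2} B. Landon and P. Sosoe. Almost-optimal bulk regularity conditions in the CLT for Wigner matrices. arXiv:2204.03419.
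\bibitem{LS} L. Li and A. Soshnikov. Central limit theorem for linear statistics of eigenvalues of band random matrices. arXiv:1304.6744.
\bibitem{MPK} S. A. Molchanov, L. A. Pastur and A. M. Khorunzhii. Limiting eigenvalue distribution for band random matrices. \emph{Theoret. Math. Phys.} 90, 1992.
\bibitem{OR} S. O'Rourke. Gaussian fluctuations of eigenvalues in Wigner random matrices. \emph{J. Stat. Phys.} 138, 2010.
\bibitem{RV} M. Rudelson and R. Vershynin. Hanson--Wright inequality and sub-gaussian concentration. \emph{Electron. Commun. Probab.} 18, 2013.
\bibitem{Sh1} M. Shcherbina. Central limit theorem for linear eigenvalue statistics of the Wigner and sample covariance random matrices. \emph{J. Math. Phys. Anal. Geom.} 7, 2011.
\bibitem{Sh2} M. Shcherbina. On fluctuations of eigenvalues of random band matrices. arXiv:1504.05762.
\bibitem{vSW} P. von Soosten and S. Warzel. Random characteristics for Wigner matrices. arXiv:1906.10677.
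\bibitem{SW} P. Sosoe and P. Wong. Regularity conditions in the CLT for linear eigenvalue statistics of Wigner matrices. arXiv:1210.5666.
\bibitem{Ti} K. Tikhomirov. The smallest singular value of random rectangular matrices with no moment assumptions on entries. \emph{Israel J. Math.} 212, 2016.
\bibitem{YY} H.-T. Yau and J. Yin. Delocalization of one-dimensional random band matrices. arXiv:2501.01718.
\end{thebibliography}

\end{document}
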